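# REFLECTING BROWNIAN MOTION IN A LIPSCHITZ DOMAIN NEED NOT HAVE A BROWNIAN FILTRATION

Claude

*Autonomous unpublished manuscript*

For every $d\ge2$ there is a bounded Lipschitz domain in $\mathbb R^d$ in which reflecting Brownian motion cannot be constructed, or even approximated, on the filtration of any Brownian motion. In bounded $C^{1+\gamma}$ domains its filtration is Brownian for every $\gamma>0$.

## 1. Introduction

We construct a Lipschitz domain in which the Skorokhod equation has no strong solution, and in which no change or enlargement of the driving Brownian motion repairs this. We also show that in a $C^{1+\gamma}$ domain an arbitrarily small change always suffices. The definitions come first.

Let $D\subset\mathbb R^d$ be a Lipschitz domain with Neumann heat semigroup $P_t$. A continuous adapted $\overline D$-valued process $X$ is a *reflecting Brownian motion with respect to* $\{\mathcal F_t\}$ if $\mathbb E[f(X_{s+t})\mid\mathcal F_s]=P_tf(X_s)$ for bounded Borel $f$. By [7, 8], such a process is strong Markov and satisfies the Skorokhod equation

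$$X_t=X_0+W_t+\int_0^t\mathbf n(X_s)\,dL_s.\tag{1.1}$$

Here $W=\int\mathbf 1_D(X)\,dX$ is an $\{\mathcal F_t\}$-Brownian motion, $\mathbf n$ is the inward unit normal, and $L$ is the boundary local time, which does not charge sets of zero surface measure. A solution of (1.1) will always mean such a process. Brownian motions other than $W$ may have finitely or countably many independent coordinates.

**THEOREM 1.1.** *For every $d\ge2$ there exist a bounded Lipschitz domain $D\subset\mathbb R^d$ and $\alpha,T>0$ with the following property. Suppose $X$ is a reflecting Brownian motion in $D$ and $B$ is a Brownian motion, both with respect to the same filtration. Then every continuous process $Y$ that is a measurable function of $B$ satisfies*

$$\mathbb P\Big(\sup_{t\le T}|X_t-Y_t|\ge\alpha\Big)\ge\alpha .$$

**COROLLARY 1.2.** *In this domain the following hold for every starting point.*

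(a) *There is no reflecting Brownian motion with respect to the natural filtration of a Brownian motion. In particular, the filtration of $X$ is not generated by a Brownian motion.*

(b) *Equation (1.1) has no strong solution, and pathwise uniqueness fails.*

Reflecting Brownian motions in smooth domains increasing to $D$ converge in law to $X$ [10]. Theorem 1.1 shows that they cannot be placed on a common filtration with $X$ so as to converge in probability. The same is true of Euler schemes and penalized equations.

A *Dini domain* is a $C^1$ domain whose normal has a modulus of continuity $\omega$ with $\int_0^1\omega(u)\,du/u<\infty$. Every $C^{1+\gamma}$ domain with $\gamma>0$ is one.

**THEOREM 1.3.** *Let $X$ solve (1.1) in a bounded Dini domain in $\mathbb R^d$, from a fixed starting point. For all $T,\varepsilon>0$ there is a $d$-dimensional Brownian motion $B$ that generates the same filtration as $X$ and satisfies $\mathbb E\sup_{t\le T}|B_t-W_t|^2<\varepsilon$.*

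One can take $B=W$ in smooth domains [17], in planar domains with Lipschitz constant at most one [3, 6], and, by the theorem of Bass and Burdzy [4], in $C^{1+\gamma}$ domains with $\gamma>1/2$. The earlier claim for all $\gamma>0$ in [9] lacked a proof of adaptedness, and it is conjectured in [4] to be false for $\gamma<1/2$. Theorem 1.3 gives an adapted representation for all $\gamma>0$, but does not decide when $B=W$ is possible. Counterexamples to uniqueness appear in [6] for some three-dimensional Lipschitz domains and in [5] for oblique reflection in a quadrant. They do not address the filtration of the process.

The absence of a strong solution is much weaker than Corollary 1.2(a). The equations of Tanaka and Tsirelson have no strong solution, yet their solutions generate Brownian filtrations; see [14], and [11] for a further example. Non-Brownian filtrations have been obtained by a change of measure [12], by a change of time [15], from Walsh's Brownian motion [1, 19], and from sticky Brownian motion [20]. We know of no earlier example arising from ordinary reflecting Brownian motion in a Lipschitz domain.

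Following Tsirelson's method of cosiness [19], we prove Theorem 1.1 by showing that two imperfectly correlated copies of $X$ cannot stay close. The boundary carries a self-similar family of thin wells, with a ratio of order $H$ between consecutive scales. One visit to a given scale contains about $H$ visits to the next smaller scale. Above a flat boundary, a separation at the smaller scale need only reach the larger one with probability of order $1/H$, so the two effects balance.

The wells upset this balance. Under any coupling, separated particles accumulate mean boundary local time at least of order $\log H$ before they come together. They therefore fail to share a deep well with probability at least of order $(\log H)/H$. Each well ends in a fork, and forks of very different widths cannot be passed in step. This last fact is a variant of Tsirelson's argument for three rays. Thin tubes were used for another purpose in [2].

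Section 2 constructs the domain and gives estimates for one particle. Theorem 1.1 is proved in Section 3 and Theorem 1.3 in Section 4.

## 2. Estimates for one particle

Identify $\mathbb R^2$ with $\mathbb C$ and write $z=x+iy$. We call the real axis the *floor* and $s=\max(-y,0)$ the *depth*. The coordinates and depth of a process $X$ are written $x_t,y_t,s_t$.

There are two parameters. First a large even integer $H$ is chosen, and then a slope $\Lambda$ that is large in terms of $H$. In Sections 2 and 3, $c$ and $C$ are positive absolute constants, and any dependence on parameters is shown by subscripts. We write $o(1)$ for a quantity that tends to $0$ as $\Lambda\to\infty$ with $H$ fixed, uniformly in starting points and couplings.

For integers $|j|<H$, call $[j-\frac14,j+\frac14]$ a *zone*. Cut each zone into intervals of length $w=H^{-3}$, called *groups*. Number the groups of all zones together as $k=1,2,\dots$, and cut the $k$th group into $H^k$ equal intervals. Under each resulting interval $[a-b,a+b]$ dig a *well* whose depth at $x$ is

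$$\min\{\Lambda(b-|x-a|),\ 2H+\Lambda|x-a|,\ 5H+H\operatorname{sgn}(x-a)\}.$$

We assume $\Lambda b>48H$ for every well. A well is then a shaft that forks at its *tip* $a-2Hi$. The short branch has a flat bottom at depth $4H$, and the long branch has one at depth $6H$. The other boundary segments, called *walls*, have slope $\pm\Lambda$. The widths of wells in different groups differ by a factor of at least $H$.

For half-integers $|m|<H$ let

$$\theta_m(z)=m+\frac z{8H}.$$

The interval $\theta_m([-H,H])=[m-\frac18,m+\frac18]$ meets no zone. Let $U$ be the upper half-plane together with the wells and their images under all finite compositions of the $\theta_m$. The mouths of these cavities do not overlap, so $U$ is the region above the graph of a $\Lambda$-Lipschitz function. Moreover,

$$\theta_m\big(\overline U\cap\{|x|\le H\}\big)=\overline U\cap\{|x-m|\le\tfrac18\}.\tag{2.1}$$

The word "well" always refers to an original well. All the smaller copies have depth less than $1$. The planar domain in Theorem 1.1 will be

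$$D=U\cap\{|x|<2H,\ y<H^2\}.$$

Let $\phi=u+iv$ map $U$ conformally onto the upper half-plane, with $\phi(z)=z+O(1/z)$ at infinity. It extends to a homeomorphism of the closures.

**LEMMA 2.1.** *On $\overline U$ we have $0\le v-y^+\le Cw$ and $|\phi(z)-(x+iy^+)|\le1/H$.*

PROOF. The bounded harmonic function $v-y$ has nonnegative boundary values, so $v\ge y^+$. Let $M=\sup_{\mathbb R}v$. The maximum principle, applied above the floor and in each cavity, gives $v\le y^++M$.

Every real point is within distance $w$ of the connected unbounded set $\partial U$. Brownian motion started there hits $\partial U$ before moving distance $2w$ with probability at least $c$. Hence $M\le(1-c)(M+2w)$, and so $M\le Cw$.

The function $\phi(z)-z$ is in the Hardy space of exponent $2$ of the half-plane, and $v=0$ on $\mathbb R\setminus[-H,H]$. Thus for $y\ge0$,

$$\int|u(x+iy)-x|^2\,dx\le Cw^2H.$$

For $t>0$ the maximum principle gives $v(z+it)\ge v(z)$, so $u_x=v_y\ge0$. If $|u-x|=\varepsilon$ at one point of a horizontal line, monotonicity makes the integral over that line at least $\varepsilon^3/3$. Therefore $|u-x|\le CH^{-5/3}$ for $y\ge0$.

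Finally, $u$ is monotone along $\partial U$. By the maximum principle, its values in a cavity lie within its range on the mouth of that cavity. $\square$

Let $X$ be a reflecting Brownian motion in $U$ and put $Z=\phi(X)$. By conformal invariance of the Dirichlet integral, $Z$ is a reflecting Brownian motion in the half-plane run with the clock $A_t=\int_0^t|\phi'(X_s)|^2ds$:

$$Z_t=Z_0+\int_0^t\phi'(X_s)\,dW_s+i\ell_t .\tag{2.2}$$

Here $\ell$ increases only when $Z$ is real. Since $U$ lies above a graph, we also have

$$y_t=y_0+\operatorname{Im}W_t+K_t,\tag{2.3}$$

where $K$ is nondecreasing and increases only when $y\le0$.

**LEMMA 2.2.** (a) *For every starting point, $t\le1$ and $\delta\le1/2$,*

$$\mathbb P\Big(\sup_{t'\le t}|Z_{t'}-Z_0|\ge\delta\Big)\le C(t+H^{-2})/\delta^2 .$$

(b) *If $y_0\le H$, the probability that $X$ reaches height $H\log^2H$ before leaving $\{|x|<H\}$ is at most $H^{-2}$.*

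(c) *Suppose $X$ starts outside the wells of a given group. The probability that it reaches depth $H/2$ in one of them before leaving $\{|x|<H\}$ is at most $CH^{-2}\log H$.*

PROOF. (a) If $y_0\ge1$, use Lemma 2.1 and the fact that $X$ is a Brownian motion until it reaches the floor. Suppose $y_0\le1$. The process $v(X_t)^2-A_t$ is a local martingale, and $(y_t^+)^2-t$ is a supermartingale by (2.3). Lemma 2.1 then gives $\mathbb EA_t\le t+Cw$. Now apply Doob's inequality and Skorokhod's formula for $\ell$.

(b) Each time $Z$ gains height $H$, it has probability at least $c$ of leaving the strip $\{|\operatorname{Re}z|\le H+1\}$ before gaining a further $H$. The probability in question is thus at most $Ce^{-c\log^2H}$.

(c) Let $a$ be a point of the group. The images under $\phi$ of its wells lie within $2/H$ of $a$. By (2.3), a particle on the floor reaches height $10/H$ before depth $1/H$ with probability at least $1/11$. Since $|Z-a|$ is a time change of a two-dimensional Bessel process, the particle then has probability at least $c/\log H$ of leaving the strip without returning to the group.

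So the mean number of passages from the floor to depth $1/H$ in this group, before leaving the strip, is at most $C\log H$. By (2.3), each passage continues to depth $H/2$ before returning to the floor with probability at most $2H^{-2}$. $\square$

**LEMMA 2.3.** *Let $L^*$ and $K^*$ be the parts of $L$ and $K$ accumulated on walls. If $x_t$ stays in one zone up to a stopping time $\tau$, then*

$$\mathbb EL^*_\tau\le C_H(1+\mathbb E\tau),\qquad \mathbb EK^*_\tau\le C_H(1+\mathbb E\tau)/\Lambda .$$

*The mean time needed to leave a well is at most $36H^2$.*

PROOF. The endpoints and centers of the mouths partition the zone. On each interval $[p,p+b]$ of this partition put $G(x)=(x-p)(p+b-x)$. The inward normal derivative of $G$ is at least $b/4$ on walls and is zero on flat bottoms. Also $G(x)+x^2$ is convex. The Itô–Tanaka formula gives the first bound.

The second bound follows because the vertical component of $\mathbf n$ on a wall is at most $1/\Lambda$. For the last assertion, note that $(y_t+6H)^2-t$ is a submartingale. $\square$

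Thus, inside a well and away from the flat bottoms, the depth is a Brownian motion plus a process whose total variation has mean $o(1)$. We will use this without further comment.

Consider the well with mouth $[a-b,a+b]$. Put $\zeta=s-2H$ and write $\zeta+i(x-a)=\varrho e^{i\vartheta}$ with $0<\vartheta<2\pi$. The well has three *legs*: the shaft $\{\zeta\le0\}$, the short branch and the long branch. To their points we assign the vectors $e=(0,-1)$, $(-1,1)$ and $(1,1)$, respectively. No two of these vectors are parallel.

**LEMMA 2.4.** *On the part $\{|\zeta|\le3H/2\}$ of the well there is a continuous map $F=(f,\zeta)$ such that:*

(a) $\big|F-|\zeta|e\big|\le Cb$;

(b) $f=2\sqrt{b\varrho/\pi}\,\cos(\vartheta/2)+O(\varrho)$ *for* $\varrho\le b/2$;

(c) *until $X$ leaves this part, $F(X)$ is a martingale plus a process whose total variation has mean $o(1)$.*

PROOF. For $a\le x\le a+b$ put

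$$t=\exp\frac{\pi(\zeta+i(x-a))}b,\qquad f=\frac{2b}\pi\log\big|\sqrt t+\sqrt{t-1}\big| .$$

This function vanishes on $\{x=a,\ \zeta\le0\}$. Extend it as an odd function of $x-a$. The result is harmonic in the vertical strip $\{|x-a|<b\}$ slit along $\{x=a,\ \zeta\ge0\}$, and its normal derivative vanishes on the sides and on the slit. Parts (a) and (b) follow from the formula.

The well is contained in the slit strip. On the part under consideration, $|\nabla f|\le C_H\varrho^{-1/2}$ and $|\nabla^2f|\le C_H\varrho^{-3/2}$. The outer walls lie within $CH/\Lambda$ of the sides, and a point of an inner wall lies within $\varrho/\Lambda$ of the slit. Hence on all walls

$$|\partial f/\partial\mathbf n|\le C_H\varrho^{-1/2}/\Lambda .$$

The harmonic function $\sqrt\varrho\sin(\vartheta/2)$ has normal derivative at least $\frac14\varrho^{-1/2}$ on the inner walls, and its gradient is bounded by $C_H$ on the outer walls. The tip is polar, so Itô's formula applies. With Lemma 2.3 it gives $\mathbb E\int\varrho^{-1/2}dL\le C_H$ up to the exit time. Applying Itô's formula to $f$ now proves (c). $\square$

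## 3. Separation of coupled particles

A *coupling* is a pair $(X,X')$ of reflecting Brownian motions with respect to one filtration. Primes mark objects belonging to $X'$. We speak of an *$r$-coupling* if the matrix $d\langle W,W'\rangle/dt$ has operator norm at most $r$. Estimates stated for fixed starting points will be applied at stopping times by conditioning.

Until further notice the particles move in $U$. They are *split* if one is at depth at least $H$, while the other is either outside the wells of that group or at depth at most $H/2$. Lemmas 3.1–3.3 hold for all couplings, with no restriction on correlation.

**LEMMA 3.1.** *There is an absolute constant $\eta\in(0,1/10)$ with the following property. Suppose the particles start at depths at least $9H/10$ in wells of different groups. Then, with probability at least $c$, we have $|s_t-s'_t|\ge\eta H$ at some time before either reaches the floor.*

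PROOF. Call the event $|s-s'|\ge\eta H$ a *gap*. Let $X$ be the particle in the wider well, so $b'\le b/H$. It reaches depth $2H$ before depth $H/2$ with probability at least $c$. We may therefore assume that $\zeta_0=0$ and that no gap has occurred.

Let $\tau$ be the first time there is a gap or $|\zeta|=H$. Put $V=F(X)-F'(X')$, and let $\lambda$ be the local time of $\zeta$ at $0$.

We alternate between waiting periods and steps. A waiting period lasts until $\tau$, or until $X$ is within $\varepsilon^2b$ of its tip, where $\varepsilon$ is a small absolute constant. If the latter happens before $\tau$, a step begins. At that moment write $q=V$ and $\rho=|\zeta'|$, and let $\Delta$ be the increment of $V$ during the step. We will define the step so that, conditionally on its beginning,

$$\mathbb E|q+\Delta|-|q|\ge c\,(b\vee\rho).\tag{3.1}$$

By Lemma 2.4(c), $\mathbb E\Delta=o(1)$. If $q\ne0$ and $\nu$ is a unit vector perpendicular to $q$, then $|p|-p\cdot q/|q|\ge(p\cdot\nu)^2/(2|p|)$ for every $p\neq0$. Hence

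$$\mathbb E|q+\Delta|-|q|\ge\mathbb E\frac{(\Delta\cdot\nu)^2}{2|q+\Delta|}-o(1).\tag{3.2}$$

Let $C_1$ be a large absolute constant.

*Case 1: $\rho\ge C_1b$.* End the step when $|\zeta|=\rho/10$ or when $\zeta'$ has changed by $\rho/2$. Its mean duration is at most $\rho^2/100+o(1)$, so the second alternative has probability at most $1/25+o(1)$.

During the step $X'$ remains in one leg, with vector $e'$, and $q=-\rho e'+O(b)$. The two directions in which $\zeta$ can leave $(-\rho/10,\rho/10)$ each have probability close to $1/2$. So with probability at least $1/3$ the step ends with $|\zeta|=\rho/10$ and with $X$ in a leg whose vector $e$ differs from $e'$.

We have $|e'\cdot\nu|\le Cb/\rho$. On the event just described, Lemma 2.4(a) therefore gives

$$|\Delta\cdot\nu|\ge\tfrac\rho{10}|e\cdot\nu|-Cb\ge c\rho .$$

Since $|q+\Delta|\le C\rho$, (3.2) yields (3.1).

*Case 2: $\rho<C_1b$.* End the step when $X$ is at distance $\varepsilon b$ from its tip or when $\zeta'$ has changed by $10\varepsilon b$. Near the tip, $X$ is a reflecting Brownian motion in a wedge. The mean duration is at most $\varepsilon^2b^2$, so the second alternative has probability at most $1/100+o(1)$.

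For small $\varepsilon$, the angle at which $X$ reaches distance $\varepsilon b$ is nearly uniform. By Lemma 2.4(a), $f'$ changes by at most $C\varepsilon b$. Lemma 2.4(b) then shows that, with probability at least $1/3$,

$$|\Delta_1|\ge c\sqrt\varepsilon\,b,\qquad|\Delta_2|\le12\varepsilon b.$$

Lemma 2.4 also gives $|q_1|\le|q_2|+C\varepsilon b$. So either $|q|\le C\varepsilon b$, for a larger $C$, or $|q_2|\ge|q|/2$. In the first case,

$$\mathbb E|q+\Delta|-|q|\ge\mathbb E|\Delta|-2|q|\ge c\sqrt\varepsilon\,b.$$

In the second, $|\Delta\cdot\nu|\ge|\Delta_1|/2-|\Delta_2|$ and $|q+\Delta|\le Cb$, so (3.2) applies. Fixing $\varepsilon$ small enough proves (3.1).

By Tanaka's formula, the mean increase of $\lambda$ during a step is at most $C(b\vee\rho)$. During a waiting period it is at most $Cb$. Indeed, each passage from $\zeta=0$ to $|\zeta|=b$ contributes mean local time at most $2b$, and comes within $\varepsilon^2b$ of the tip with probability at least $c$. By convexity, a waiting period decreases the mean of $|V|$ by at most $o(1)$, which is absorbed by the gain in the preceding step.

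Let $\tau^*$ be $\tau$, or the end of the step in progress at $\tau$ if there is one. Steps do not accumulate, by continuity. Summing over steps and waiting periods gives

$$\mathbb E|V_{\tau^*}|\ge c\,\mathbb E\lambda_\tau-Cb\ge c\,\mathbb E|\zeta_\tau|-Cb .\tag{3.3}$$

Let $p_1$ be the probability of a gap at $\tau$. If there is no gap, then $\tau^*=\tau$ and $|\zeta_\tau|=H$. In that case $|V_\tau|\le C\eta H+Cb$, unless one particle is in a long branch and the other in a short branch. Let $p_2$ be the probability of this exception. From (3.3),

$$c(1-p_1)H\le C(p_1+p_2+\eta)H+C,$$

with constants independent of $\eta$. For small $\eta$ we obtain $p_1+p_2\ge c$.

In the exceptional case both depths lie in $[2.9H,3.1H]$. The particle in the long branch reaches depth $5H$ before $2.5H$ with probability at least $c$. A gap must occur by then, since otherwise the other particle would stay in its short branch. $\square$

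For a constant $\kappa$ chosen in the next lemma, say that the particles are *apart* if $|x-x'|\ge\kappa H$. Let $\mathcal E$ be the event that they are apart at some time before either leaves $\{|x|<H\}$.

**LEMMA 3.2.** *There is an absolute constant $\kappa\in(0,1/100)$ such that $\mathbb P(\mathcal E)\ge c$ whenever the particles start split in $\{|x|\le3H/4\}$.*

PROOF. Either there is a gap initially or Lemma 3.1 applies. So we may assume $s_0\ge s'_0+\eta H$, with $X$ in a well and $|x_0|\le3H/4+1$.

Put $\mu=1/(\kappa H)$. Let $\tau$ be the time when $X$ reaches the floor, and let $\tau'$ be the first time that $|x'_t-x_0|\ge2\kappa H$. Then $\{\tau'<\tau\}\subset\mathcal E$.

By (2.3), the time $X'$ takes to reach $\{y\ge\kappa H\}$ has Laplace transform at $\mu^2/2$ at least $e^{-\mu s'_0-1}$. From there, by scaling, it has probability at least $c$ of moving $4\kappa H$ horizontally within time $\mu^{-2}$ without touching the floor. Thus

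$$\mathbb Ee^{-\mu^2\tau'/2}\ge c_1e^{-\mu s'_0},$$

where $c_1$ does not depend on $\kappa$.

Suppose $s_0\le4H$. The function $\cosh(\mu(s_0-s)^+)$ has zero derivative at both flat bottoms. So, until $\tau$, the process $e^{-\mu^2t/2}\cosh(\mu(s_0-s_t)^+)$ is a supermartingale up to an error $o(1)$. This gives $\mathbb Ee^{-\mu^2\tau/2}\le2e^{-\mu s_0}+o(1)$. If $s_0>4H$, use the same argument first up to depth $4H$ and then up to the floor. In both cases

$$\mathbb Ee^{-\mu^2\tau/2}\le4e^{-\mu s_0}+o(1).$$

Consequently,

$$\mathbb P(\tau'<\tau)\ge\mathbb E\big[e^{-\mu^2\tau'/2}-e^{-\mu^2\tau/2}\big]\ge e^{-\mu s'_0}\big(c_1-4e^{-\eta/\kappa}\big)-o(1).$$

Choose $\kappa$ so that $4e^{-\eta/\kappa}\le c_1/2$, and note that $\mu s_0'\le6/\kappa$. $\square$

Fix a smooth even probability density $\chi$ supported in $[-\frac1{10},\frac1{10}]$, and put

$$g(z)=\int\chi(t)\log|z-t|\,dt .$$

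This function is harmonic in the upper half-plane and smooth on its closure. It satisfies $|\nabla g(z)|\le C/(1+|z|)$, and $\partial g/\partial y=\pi\chi$ on the real axis.

**LEMMA 3.3.** *Let $0<\delta<1/8$ and let $H$ be large in terms of $\delta$. Suppose $\psi=\sum_{|j|<H}a_jg(\cdot-j)$, where $|a_j|\le1$ and $\sum a_j=0$. Every coupling started in $\{|x|<H/2\}$ satisfies*

$$|\psi(Z_0)-\psi(Z'_0)|\le2\delta\|\nabla\psi\|_\infty+2\sup_{|\operatorname{Re}z|\ge2H/5}|\psi(z)|+C_\delta(H+\|\psi\|_\infty)\,\mathbb P(\mathcal E).$$

PROOF. Let $\tau$ be the first time the particles are split or apart. Let $p$ be the probability that $\tau$ occurs before either leaves $\{|x|<3H/4\}$. By Lemma 3.2, $p\le C\,\mathbb P(\mathcal E)$. Define

$$\sigma=\tau\wedge\inf\{t:|Z_t-Z'_t|\le2\delta\ \text{ or }\ |x_t|\vee|x'_t|\ge H/2\}.$$

If $\sigma<\tau$ and one particle has $|x|=H/2$ at time $\sigma$, then both have $|\operatorname{Re}Z|\ge2H/5$. Hence

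$$\mathbb E|\psi(Z_\sigma)-\psi(Z'_\sigma)|\le2\delta\|\nabla\psi\|_\infty+2\sup_{|\operatorname{Re}z|\ge2H/5}|\psi|+2\|\psi\|_\infty\,p .$$

Let $\hat\ell$ be the part of $\ell$ accumulated while $Z$ is within $1/10$ of an integer. By (2.2), the finite variation part of $\psi(Z)$ is bounded by $C\hat\ell$. By symmetry between the particles, it remains to show that

$$\mathbb E\hat\ell_\sigma\le C_\delta Hp.\tag{3.18}$$

We define successive *attempts*. An attempt begins at the first available time before $\sigma$ at which $y\le0$ and $x$ is within $1/8$ of an integer. Fix a small $t_0=t_0(\delta)$. The first part of the attempt ends as soon as one of the following occurs:

- $s\ge\sqrt{t_0}$;
- time $t_0$ has elapsed;
- $Z$ or $Z'$ has moved by $\delta/4$.

In the first case the attempt continues until $X$ returns to the floor. Otherwise it is over.

During the first part, $x$ stays in one zone. A Brownian motion falls by $2\sqrt{t_0}$ within time $t_0$ with probability greater than $0.04$. By Lemmas 2.2(a) and 2.3, for small $t_0$ and large $H$ the first case has probability at least $0.02$.

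When it occurs, $|Z-Z'|>\delta$, so $X'$ is outside the wells of the group containing $X$. The probability that $X$ then reaches depth $H$ before the floor is at least $\sqrt{t_0}/H-o(1)$. Discard the event of Lemma 2.2(c) for $X'$, which has probability at most $CH^{-2}\log H$. On what remains, the particles are split when $X$ reaches depth $H$, unless they were apart earlier.

Throughout the attempt $|x|\le H/2+1$, and before $\tau$ we have $|x-x'|<\kappa H$. Thus each attempt has conditional probability at least $c_\delta/H$ of containing $\tau$, with neither particle having left $\{|x|<3H/4\}$ by then. These events are disjoint for different attempts. The mean number of attempts is therefore at most $C_\delta Hp$.

By Lemma 2.1, the attempts cover all times before $\sigma$ at which $\hat\ell$ increases. During an attempt $\operatorname{Im}Z\le1$, so by (2.2) the mean increase of $\ell$ is at most $1$. This proves (3.18). $\square$

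Define the following subsets of $\overline U$:

$$Q=\{|x|<H,\ y<H\log^2H\},\quad Q_1=\{|x|\le\tfrac H8,\ y\le\tfrac H8\},\quad Q_2=\{|x|\le\tfrac H{16},\ y\le\tfrac H{16}\}.$$

**COROLLARY 3.4.** *Let $m$ be a half-integer with $|m|\le H/4+1$, and consider a coupling started in $\{|x|<H/2\}$.*

(a) *If $X_0\in\theta_m(Q_2)$ and $X'_0\notin\theta_m(Q_1)$, then $\mathbb P(\mathcal E)\ge c/H$.*

(b) *If $X_0,X'_0\in\theta_m(\overline Q)$ and $|x_0-x'_0|\ge\kappa/8$, then $\mathbb P(\mathcal E)\ge c(\log H)/H$.*

PROOF. (a) Put $g_j=g(\cdot-j)-g(\cdot-j-1)$, with $g_j(\infty)=0$. As $j\to+\infty$,

$$g(z-j)=\int\chi(t)\log(j+t)\,dt-\frac{\operatorname{Re}z}j-\frac{\operatorname{Re}z^2}{2j^2}+O(j^{-3}).$$

Suppose $g_j(z)=g_j(z')$ for all $j$. Then $g(z-j)-g(z'-j)$ is constant in $j$, and hence zero. The expansion gives $\operatorname{Re}z=\operatorname{Re}z'$ and $\operatorname{Re}z^2=\operatorname{Re}z'^2$, so $z=z'$. It also shows that the $g_j$ have no common finite zero. Thus they separate the points of the closed half-plane together with $\infty$.

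By Lemma 2.1, $|Z_0-m|\le1$ and $|Z_0-Z_0'|\ge1/200$. By compactness and translation by integers, some $j$ with $|j-m|\le C$ satisfies $|g_j(Z_0)-g_j(Z'_0)|\ge c$. Apply Lemma 3.3 to $g_j$ with a small absolute $\delta$. The supremum appearing there is $O(1/H)$.

(b) Summing over half-integers $k\in[H^{1/4},H^{1/2}]$, put

$$\psi(z)=\sum_k\big[g(z-m+k)-g(z-m-k)\big]=\sum_k\int\chi(t)\log\Big|\frac{k+t+(z-m)}{k+t-(z-m)}\Big|\,dt .$$

The gradient bound for $g$ gives

$$\|\nabla\psi\|_\infty\le C\log H,\qquad\|\psi\|_\infty\le CH^{1/2}\log H,\qquad\sup_{|\operatorname{Re}z|\ge2H/5}|\psi|\le C\sum_k\frac kH\le C .$$

For $|z-m|\le\log^2H$, expanding the logarithm gives

$$\psi(z)=\beta\operatorname{Re}(z-m)+O(H^{-1/2}\log^6H),\qquad\beta=2\sum_k\int\frac{\chi(t)}{k+t}\,dt\ge\tfrac13\log H .$$

So $|\psi(Z_0)-\psi(Z'_0)|\ge c\log H$. Apply Lemma 3.3 with a small absolute $\delta$. $\square$

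**PROPOSITION 3.5.** *One can fix $H$ and $\Lambda$ so that the following holds for every $r<1$. For each $r$-coupling started in $Q_1\times Q_1$, the particles are apart before either leaves $Q$ with probability at least $c/H$.*

PROOF. Let $\pi_r$ be the infimum of this probability over all such couplings. We will show that

$$\pi_r>0\qquad\text{and}\qquad\pi_r\ge\min\{c/H,\ c\,\pi_r\log H\}.\tag{3.19}$$

Once $c\log H\ge2$, these inequalities imply the proposition.

*Positivity.* We may assume that the particles do not start apart. Stop when they are apart or when $|Z|\vee|Z'|=H/2$. Put

$$\Psi=\operatorname{Re}(Z-Z')-\frac{|Z|^2+|Z'|^2}{2H}.$$

By (2.2), the drift of $\Psi$ is $-(dA+dA')/H$. Its martingale part is the sum of an integral against $W$ and an integral against $W'$, whose quadratic variations are at least $dA/4$ and $dA'/4$. For an $r$-coupling it follows that

$$d\langle\Psi\rangle\ge(1-r)(dA+dA')/4.$$

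Hence $e^{\mu\Psi}$ is a submartingale for $\mu=8/((1-r)H)$.

Initially $\Psi\ge-H/20$. At the stopping time $\Psi\le H$, and $\Psi\le-H/10$ unless the particles are apart. Optional stopping gives

$$\pi_r\ge e^{-\mu H}\big(e^{-\mu H/20}-e^{-\mu H/10}\big)>0.$$

*Counting visits.* Let $\tau$ be the exit time of $X$ from $\{|x|<H/4,\ y<H\}$. Let $t_1<t_2<\cdots$ be the successive entrances of $X$ into $\bigcup_m\theta_m(Q_2)$, where between entrances $X$ is required to visit $\{x\in\mathbb Z\}$.

From any real point, $Z$ has probability at least $c$ of moving horizontally by $2$ and then coming within $1/200$ of a half-integer, all before $\ell$ increases by $1$. By Lemma 2.1, this gives $\mathbb E\ell_{t_n\wedge\tau}\le Cn$. By scaling, $\mathbb P(\ell_\tau\ge H)\ge2c_0$ for an absolute $c_0>0$. So there is an integer $n\ge cH$ with

$$\mathbb P(t_n<\tau)\ge c_0.\tag{3.20}$$

*The recursion.* Let $\sigma_1$ be the first time the pair satisfies the hypothesis of Corollary 3.4(b) for some $|m|\le H/4+1$. Let $\sigma_2$ be the first $t_i$ at which $X\in\theta_m(Q_2)$ and $X'\notin\theta_m(Q_1)$. Let $\sigma$ be the minimum of $\sigma_1$, $\sigma_2$ and the first time the particles are apart.

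Let $\tau_Q$ be the first time either particle leaves $Q$. Up to $\sigma\wedge\tau$ both are in $\{|x|<H/2\}$. By Lemma 2.2(b), the exit from $Q$ is through the top with probability at most $2H^{-2}$.

Suppose first that $\mathbb P(\sigma\le\tau)\ge c_0/2$. Corollary 3.4, applied at $\sigma$, gives $\mathbb P(\mathcal E)\ge c/H$. Subtracting $2H^{-2}$ yields the first term of the minimum in (3.19).

Otherwise, (3.20) gives

$$\mathbb P(t_i<\sigma\wedge\tau\wedge\tau_Q)\ge c_0/3,\qquad i\le n .$$

On this event both particles are in the same set $\theta_m(Q_1)$ at time $t_i$. Rescale their subsequent motion by $\theta_m^{-1}$ and Brownian scaling. Once either rescaled particle leaves $Q$, continue the two independently in $U$. By (2.1), the result is an $r$-coupling started in $Q_1\times Q_1$.

So, with conditional probability at least $\pi_r$, the time $\sigma_1$ occurs before either original particle leaves $\theta_m(Q)$. In that case $t_i<\sigma_1<t_{i+1}\wedge\tau_Q$. These events are disjoint for different $i$, and therefore

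$$\mathbb P(\sigma_1<\tau_Q)\ge cH\pi_r .$$

Apply Corollary 3.4(b) and Lemma 2.2(b) at $\sigma_1$. The particles are apart before $\tau_Q$ with probability at least

$$cH\pi_r\Big(\frac{c\log H}H-\frac2{H^2}\Big)\ge c\,\pi_r\log H.$$

This proves (3.19). $\square$

The next lemma supplies the couplings to which Proposition 3.5 will be applied.

**LEMMA 3.6.** *Let $X$ and $B$ be as in Theorem 1.1 and let $0\le r\le1$. There are copies $(X,B)$ and $(X',B')$ of this pair such that $(X,X')$ is an $r$-coupling and*

$$B'=rB+\sqrt{1-r^2}\,\widetilde B,$$

*where $\widetilde B$ is a Brownian motion independent of $B$. Given $(B,\widetilde B)$, the processes $X$ and $X'$ are independent.*

PROOF. Define $B'$ as stated. Given $(B,\widetilde B)$, sample $X$ and $X'$ independently from the conditional law of the original process, evaluated at $B$ and $B'$ respectively. Then $(X,B)$ is independent of $\widetilde B$. The construction is symmetric under an orthogonal change of $(B,\widetilde B)$.

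Fix $s<t$. Let $G$ be a bounded functional of $(X,B,\widetilde B)$ on $[0,s]$, and let $G'$ be a bounded functional of $X'$ on $[0,s]$. The increments of $B'$ after $s$ are independent of the past of $(X',B')$. Hence $\mathbb E[G'\mid X,B,\widetilde B]$ depends only on $B'|_{[0,s]}$.

It follows that $\mathbb E[(M_t-M_s)GG']=0$ for every martingale $M$ of the filtration of $(X,B,\widetilde B)$. Such martingales therefore remain martingales in the joint filtration. In particular, $X$ is a reflecting Brownian motion in that filtration, and by symmetry so is $X'$.

Take the Kunita–Watanabe decompositions

$$W=\int J\,dB+N,\qquad W'=\int J'\,dB'+N'.$$

Here $\|J\|,\|J'\|\le1$, and $N$ and $N'$ are orthogonal to both $B$ and $\widetilde B$. By Itô's representation theorem, $\mathbb E[(N_t-N_s)G\mid B,\widetilde B]=0$. Conditional independence then gives

$$\mathbb E[(N_t-N_s)(N'_t-N'_s)^{\mathsf T}GG']=0.$$

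Thus $\langle N,N'\rangle=0$, and $d\langle W,W'\rangle=rJJ'^{\mathsf T}dt$. $\square$

PROOF OF THEOREM 1.1. Let $d=2$ and consider any $r$-coupling in $D$ with $r<1$. Let $S$ be the time when $X$ first enters $Q_2$, and let $S'$ be its next exit time from $Q$.

If $X'_S\notin Q_1$, then $|X_S-X'_S|\ge H/16$. Otherwise Proposition 3.5 applies, because $D$ and $U$ agree near $Q$. So with probability at least $c/H$ the distance between the particles reaches $\kappa H$ before $S'$.

The transition density is continuous and positive on $\overline D\times\overline D$ [8]. Hence $\mathbb P(S'>T)\to0$ as $T\to\infty$, uniformly in the starting point. There are therefore $\alpha,T>0$, independent of $r$ and of the coupling, such that

$$\mathbb P(\|X-X'\|\ge3\alpha)\ge2\alpha,$$

where $\|\cdot\|$ is the supremum norm on $[0,T]$.

Use the coupling of Lemma 3.6, and let $Y'$ be the same function of $B'$ that $Y$ is of $B$. Then

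$$2\alpha\le2\,\mathbb P(\|X-Y\|\ge\alpha)+\mathbb P(\|Y-Y'\|\ge\alpha).$$

As $r\to1$, we have $B'\to B$, and the law of $B'$ does not change. By Lusin's theorem the last term tends to $0$. This proves the theorem for $d=2$.

For $d\ge3$ take $D\times(0,1)^{d-2}$. The first two coordinates of a reflecting Brownian motion in this domain form a reflecting Brownian motion in $D$ with respect to the same filtration. $\square$

PROOF OF COROLLARY 1.2. Part (a) and the absence of a strong solution follow by taking $Y=X$. Lemma 3.6 with $B=W$ and $r=1$ gives two solutions that have the same starting point, are driven by the same $W$, and are conditionally independent given $W$. If they were equal, $X$ would be a function of $W$, contrary to Theorem 1.1. $\square$

## 4. Dini domains

In this section $D$ is a bounded Dini domain, $X_0$ is fixed, and $\{\mathcal F_t\}$ is the augmented filtration of $X$. Constants may depend on $D$. Let $\mathcal B$ be the set of $d$-dimensional $\{\mathcal F_t\}$-Brownian motions started at $0$.

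We first approximate $X$ by alternating synchronous coupling with the mirror coupling of [16].

**LEMMA 4.1.** *For all $a,T>0$ there are $B\in\mathcal B$ and a continuous process $Y$ adapted to $B$ such that $\mathbb P(\sup_{t\le T}|X_t-Y_t|\ge a)\le a$.*

PROOF. We may take $a$ small. Write $D=\{\Theta>0\}$, where $\Theta$ is a negative constant outside a compact set, $\nabla\Theta\ne0$ on $\{\Theta=0\}$, and $\nabla\Theta$ has a concave Dini modulus $\omega$. Mollification at scale $\delta$ gives functions $\Theta_\delta$ with

$$|\Theta_\delta-\Theta|\le C\delta\omega(\delta),\qquad|\nabla\Theta_\delta-\nabla\Theta|\le C\omega(\delta),\qquad|\nabla^2\Theta_\delta|\le C/\delta .$$

Let $\delta=2^{-n}a$, and let $D_\delta$ be the component of $\{\Theta_\delta+2C\delta\omega(\delta)>0\}$ containing $\overline D$. This is a smooth domain.

We let $Y$ solve the Skorokhod equation in $D_\delta$ from $X_0$, driven by $B=\int O\,dW$. To specify $O$, put $R=|X-Y|$ and $e=(X-Y)/R$. Use $O=I$ until $R=2\delta$, then $O=I-2ee^{\mathsf T}$ until $R=\delta$, and repeat. Once $R$ reaches $a$, use $O=I$ forever.

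In each phase, $Y$ solves a reflected equation in a smooth domain with a bounded coefficient that is Lipschitz in $(X,Y)$. It therefore has an $\{\mathcal F_t\}$-adapted solution [17, 18]. The phases do not accumulate, by continuity. Thus $B\in\mathcal B$, and pathwise uniqueness in $D_\delta$ makes $Y$ adapted to $B$.

Let $\Gamma$ be the sum of the two boundary local times. For $\delta\le h\le a$, the function $h\arctan(\Theta_h/h)$ is bounded by $Ch$ and has Laplacian bounded by $C/h$. Its normal derivative is at least $c$ on both boundaries. By Itô's formula, for stopping times $\sigma\le\tau$,

$$\mathbb E[\Gamma_\tau-\Gamma_\sigma\mid\mathcal F_\sigma]\le C\big(h+h^{-1}\mathbb E[\tau-\sigma\mid\mathcal F_\sigma]\big).\tag{4.1}$$

In particular, $\mathbb E\Gamma_T$ is bounded uniformly in $\delta$.

Put $\bar R=R\vee\delta$. Taylor's formula for $\Theta$ shows that $(X-Y)\cdot\mathbf n(X)\le C\bar R\,\omega(\bar R)$ when $X\in\partial D$. The corresponding inequality holds when $Y\in\partial D_\delta$. During a synchronous phase it follows that $dR^2\le C\delta\omega(\delta)\,d\Gamma$. So the number $N$ of mirror phases begun by time $T$ satisfies

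$$\mathbb EN\le C_{a,T}\,\omega(\delta)/\delta .\tag{4.2}$$

During a mirror phase,

$$dR\le2e\cdot dW+C\omega(R)\,d\Gamma,\qquad d\langle R\rangle=4\,dt.$$

Start at $R=\rho\in[2\delta,a/2]$, and let $\tau$ be the time needed to leave $(\rho/2,2\rho)$. Apply Itô's formula to the increasing concave function $R(8\rho-R)$, and use (4.1) with $h=\rho$. This gives

$$4\,\mathbb E(\tau\wedge t)\le C\rho^2+C\omega(\rho)\,\mathbb E(\tau\wedge t).$$

Since $a$ is small, $\mathbb E\tau\le C\rho^2$. Using (4.1) again, $\mathbb ER_\tau\le\rho+C\rho\,\omega(\rho)$. The probability of leaving at $2\rho$ is thus at most $p(\rho)=\frac13+C\omega(\rho)$.

Define $G$ on the levels $2^k\delta$, $0\le k\le n$, by $G(\delta)=0$ and

$$G(2^{k+1}\delta)-G(2^k\delta)=\prod_{j=1}^k\frac{1-p(2^j\delta)}{p(2^j\delta)}.$$

The Dini condition makes this product at least $c2^k$. Observed at successive levels, $G(R)$ is a supermartingale. A mirror phase therefore reaches $a$ with probability at most $1/G(a)\le C\delta/a$. Together with (4.2), this gives

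$$\mathbb P\Big(\sup_{t\le T}R_t\ge a\Big)\le C_{a,T}\,\omega(\delta).$$

Take $n$ large. $\square$

We pass from approximate to exact generation by a category argument. The use of piecewise constant rotations to obtain dense families of generating Brownian motions is due to Émery [13].

PROOF OF THEOREM 1.3. The set $\mathcal B$ is complete for the metric whose square is $\sum_n2^{-n}\mathbb E|B_n-B'_n|^2$. For a square integrable $\mathcal F_\infty$-measurable vector $\xi$, put

$$\Delta(\xi,B)=\|\xi-\mathbb E[\xi\mid B]\|_2 .$$

Bounded uniformly continuous functionals of $X$ on compact time intervals are dense in $L^2$. So Lemma 4.1 gives

$$\inf_{B\in\mathcal B}\Delta(\xi,B)=0.\tag{4.3}$$

The set $\mathcal O=\{B:\Delta(\xi,B)<\varepsilon\}$ is open, because $\mathbb E[\xi\mid B]$ can be approximated by bounded continuous functionals of $B$. We claim that $\mathcal O$ is also dense.

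Fix $B\in\mathcal B$, an integer $T$, and $0<\eta<\varepsilon$. By (4.3), choose $V\in\mathcal B$ with $\Delta((\xi,B_T),V)<\eta$. Then

$$\mathbb E[B_T\mid V]=\int_0^TJ\,dV,$$

where $J$ is the predictable projection of $d\langle B,V\rangle/dt$ on the filtration of $V$. The singular values $\lambda_i$ of $J$ lie in $[0,1]$. If $O$ is a measurably chosen orthogonal polar factor of $J$, then

$$\mathbb E\int_0^T|J-O|^2dt=\mathbb E\int_0^T\sum_i(1-\lambda_i)^2dt\le\mathbb E\int_0^T\sum_i(1-\lambda_i^2)\,dt=\Delta(B_T,V)^2<\eta^2 .$$

Approximate $O$ within $\eta$ in $L^2$ by an orthogonal process $O'$ that is predictable for $V$ and constant on the intervals of a deterministic partition. Set $O'=I$ after $T$, and put $B'=\int O'\,dV$. Then $\|B'_T-B_T\|_2\le3\eta$.

Inverting the rotations one interval at a time shows that $B'$ and $V$ generate the same filtration. Hence $B'\in\mathcal O$. Since $T$ can be large and $\eta$ small, $\mathcal O$ is dense.

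Apply Baire's theorem to a countable dense set of variables $\xi$ and to $\varepsilon=1/k$. The $B$ that generate $\mathcal F_\infty$ form a dense subset of $\mathcal B$. For such a $B$ and $\xi\in L^2(\mathcal F_t)$,

$$\xi=\mathbb E[\xi\mid B]=\mathbb E[\xi\mid B_s,\ s\le t],$$

because the increments of $B$ after $t$ are independent of $\mathcal F_t$. Thus $B$ generates $\{\mathcal F_t\}$. Choose it close to $W$ and apply Doob's inequality. $\square$

REMARK 4.2. Our results leave open the case of general $C^1$ domains in dimension $d\ge3$. The Lipschitz constant in Theorem 1.1 is very large, and we do not know how small it can be made. In the plane it must exceed one, by [3].

## REFERENCES

[1] BARLOW, M. T., ÉMERY, M., KNIGHT, F. B., SONG, S. and YOR, M. (1998). Autour d'un théorème de Tsirelson sur des filtrations browniennes et non browniennes. *Séminaire de Probabilités XXXII. Lecture Notes in Math.* **1686** 264–305.

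[2] BASS, R. F. and BURDZY, K. (2000). Fiber Brownian motion and the "hot spots" problem. *Duke Math. J.* **105** 25–58.

[3] BASS, R. F. and BURDZY, K. (2006). Pathwise uniqueness for reflecting Brownian motion in certain planar Lipschitz domains. *Electron. Comm. Probab.* **11** 178–181.

[4] BASS, R. F. and BURDZY, K. (2008). On pathwise uniqueness for reflecting Brownian motion in $C^{1+\gamma}$ domains. *Ann. Probab.* **36** 2311–2331.

[5] BASS, R. F. and BURDZY, K. (2024). Pathwise non-uniqueness for Brownian motion in a quadrant with oblique reflection. arXiv:2405.06144.

[6] BASS, R. F., BURDZY, K. and CHEN, Z.-Q. (2005). Uniqueness for reflecting Brownian motion in lip domains. *Ann. Inst. H. Poincaré Probab. Statist.* **41** 197–235.

[7] BASS, R. F. and HSU, P. (1990). The semimartingale structure of reflecting Brownian motion. *Proc. Amer. Math. Soc.* **108** 1007–1010.

[8] BASS, R. F. and HSU, P. (1991). Some potential theory for reflecting Brownian motion in Hölder and Lipschitz domains. *Ann. Probab.* **19** 486–508.

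[9] BASS, R. F. and HSU, E. P. (2000). Pathwise uniqueness for reflecting Brownian motion in Euclidean domains. *Probab. Theory Related Fields* **117** 183–200.

[10] BURDZY, K. and CHEN, Z.-Q. (1998). Weak convergence of reflecting Brownian motions. *Electron. Comm. Probab.* **3** 29–33.

[11] COX, A. M. G. and ROBINSON, B. A. (2022). SDEs with no strong solution arising from a problem of stochastic control. arXiv:2205.02519.

[12] DUBINS, L., FELDMAN, J., SMORODINSKY, M. and TSIRELSON, B. (1996). Decreasing sequences of $\sigma$-fields and a measure change for Brownian motion. *Ann. Probab.* **24** 882–904.

[13] ÉMERY, M. (2005). On certain almost Brownian filtrations. *Ann. Inst. H. Poincaré Probab. Statist.* **41** 285–305.

[14] ÉMERY, M. and SCHACHERMAYER, W. (1999). A remark on Tsirelson's stochastic differential equation. *Séminaire de Probabilités XXXIII. Lecture Notes in Math.* **1709** 291–303.

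[15] ÉMERY, M. and SCHACHERMAYER, W. (1999). Brownian filtrations are not stable under equivalent time-changes. *Séminaire de Probabilités XXXIII. Lecture Notes in Math.* **1709** 267–276.

[16] LINDVALL, T. and ROGERS, L. C. G. (1986). Coupling of multidimensional diffusions by reflection. *Ann. Probab.* **14** 860–872.

[17] LIONS, P.-L. and SZNITMAN, A.-S. (1984). Stochastic differential equations with reflecting boundary conditions. *Comm. Pure Appl. Math.* **37** 511–537.

[18] SŁOMIŃSKI, L. (1993). On existence, uniqueness and stability of solutions of multidimensional SDE's with reflecting boundary conditions. *Ann. Inst. H. Poincaré Probab. Statist.* **29** 163–198.

[19] TSIRELSON, B. (1997). Triple points: From non-Brownian filtrations to harmonic measures. *Geom. Funct. Anal.* **7** 1096–1142.

[20] WARREN, J. (1999). On the joining of sticky Brownian motion. *Séminaire de Probabilités XXXIII. Lecture Notes in Math.* **1709** 257–266.
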